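# Rigidity of horospherical products without a growth gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ferragut proved that a quasi-isometry between horospherical products of admissible hyperbolic spaces is close to a product map, provided that in each product the two factors have different growth exponents. We remove this condition. We also remove the convexity assumption, replace the measure axioms by a weaker growth condition on the source alone, and prove the corresponding theorem for sublinear bilipschitz equivalences.

## 1. Introduction

### 1.1 Setting

A *horopointed space* is a metric space $X$ with a 1-Lipschitz *height* $h:X\to\mathbb R$ that satisfies two axioms. Put $\langle x,y\rangle=\frac12\big(h(x)+h(y)-d(x,y)\big)$.

- **(H1)** For some $\delta\ge0$ and all $x,y,z$, we have $\langle x,z\rangle\ge\min(\langle x,y\rangle,\langle y,z\rangle)-\delta$.
- **(H2)** Every point lies on a *vertical line*, that is, an isometric embedding $\xi:\mathbb R\to X$ with $h(\xi(t))=t$.

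The model is a Gromov hyperbolic space with a Busemann function. Vertical lines converge downwards and branch upwards, so our height is the negative of the one in [F1]. The *horospherical product* is
$$X\bowtie Y=\{(x,y):h(x)+h(y)=0\},\qquad h(x,y)=h(x),$$
with the metric $\max(d_X,d_Y)$. We write $Z=X\bowtie Y$ and $Z'=X'\bowtie Y'$. A *product map* $Z\to Z'$ has the form $(x,y)\mapsto(f_X(x),f_Y(y))$. Exchanging the two factors of a product reverses its height.

We say that $X$ has *bounded growth* if it has an $r_0$-dense subset, called a net, such that every ball of radius $r\ge1$ contains at most $e^{\Lambda r}$ net points. Let
$$D(x,r)=\{z:h(z)=h(x),\ d(x,z)\le2r\},$$
and let $N(x,r)$ count the net points within $r_0$ of $D(x,r)$. Changing the net changes $N$ by a bounded factor. Put
$$\underline m(X)=\liminf_{r\to\infty}\ \inf_x\frac{\log N(x,r)}r,\qquad \overline m(X)=\limsup_{r\to\infty}\ \sup_x\frac{\log N(x,r)}r .$$
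The space has *uniform growth* $m$ if both numbers equal $m$. It has *regular growth* $m$ if $N(x,r)\asymp e^{mr}$.

Ferragut's *admissible* spaces are proper, geodesically complete, Busemann convex hyperbolic spaces with horospherical measures satisfying his axioms (E1)–(E3). They have positive regular growth (§2.1).

### 1.2 Previous results

Farb and Mosher [FM1, FM2] treated the solvable Baumslag–Solitar groups and the other finitely presented non-polycyclic abelian-by-cyclic groups. Eskin, Fisher and Whyte proved product rigidity for $\mathrm{Sol}(m,n)$ and for Diestel–Leader graphs, with unequal exponents in [EFW1] and equal exponents in [EFW2]. Peng [P] treated a class of unimodular abelian-by-abelian Lie groups. The strongest results I know are the following two.

- **Ferragut** [F1, Theorem 4.1]. If $X,Y,X',Y'$ are admissible with exponents $m>n$ and $m'>n'$, then every quasi-isometry $Z\to Z'$ is at bounded distance from a product map.
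- **OpenAI** [O]. Self-quasi-isometries of a simply connected, unimodular, real-triangulable Lie group act affinely on height, up to bounded error. This covers products of two Heintze groups with equal exponents.

Deng and Ni [DN] use Ferragut's theorem to study groups quasi-isometric to products of Heintze, tree and millefeuille factors with unequal exponents. In particular, they show that there is no such finitely generated group.

### 1.3 New results

Our hypothesis concerns only the source.

> **(G)** $X$ and $Y$ have bounded growth, $Y$ has uniform growth $n>0$, and $\underline m(X)\ge n$.

Any two spaces of positive uniform growth satisfy (G) in one of the two orders.

**Theorem A.** *Let $X,Y$ satisfy (G), and let $X',Y'$ be arbitrary horopointed spaces. Let $f:Z\to Z'$ be a $(K,A)$-quasi-isometry. After possibly exchanging $X'$ and $Y'$, the map $f$ is at bounded distance from a product map $(f_X,f_Y)$ whose components are quasi-isometries. The bound depends only on $K$, $A$ and the spaces.*

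This contains Ferragut's theorem and extends it in three ways.

1. Equal exponents are allowed, for all admissible spaces, homogeneous or not.
2. No growth or branching condition is imposed on the target.
3. No convexity or measure is needed, and $X$ need not have a growth exponent. For example, $Y$ may be the binary tree and $X$ any tree whose vertices have between 2 and 100 children.

Write $|p|$ for the distance to a base point. Following Cornulier [C], a map $f:Z\to Z'$ is a *sublinear bilipschitz equivalence* (SBE) if there are a constant $K$ and a nondecreasing function $v(r)=o(r)$ such that $d(p',f(Z))\le v(|p'|)$ for all $p'\in Z'$, and
$$K^{-1}d(p,q)-v(r)\le d(fp,fq)\le Kd(p,q)+v(r)\qquad\text{whenever }|p|,|q|\le r.$$
Grayevsky and Pallier [GP] proved a splitting theorem for SBEs of direct products. To my knowledge, the next theorem is new even for Sol and for Diestel–Leader graphs.

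**Theorem B.** *Let $X,Y$ satisfy (G), and let $X',Y'$ have bounded growth.*

1. *For every SBE $f:Z\to Z'$, after possibly exchanging $X'$ and $Y'$, there is a product map $\hat f$ with $d(fp,\hat fp)=o(|p|)$.*
2. *If such an $f$ exists and the four factors have uniform growth $m,n,m',n'$, then $m/n=m'/n'$ after the same exchange. In particular, two groups $\mathrm{Sol}(m,n)$ with $m,n>0$ are SBE only if they are isomorphic.*
3. *If $X$ has uniform growth $m>n$, then $Z$ is not SBE to any finitely generated group.*

Call a coarsely surjective map $g$ of horopointed spaces a *$\lambda$-similarity* if $d(gx,g\bar x)=\lambda d(x,\bar x)+O(1)$ and $h(gx)=\lambda h(x)+O(1)$. Let $\mathrm{Sim}(X)$ be the group of 1-similarities of $X$ modulo bounded distance.

**Corollary C.** *Let the four factors have positive regular growth. Up to bounded distance and exchange of $X'$ and $Y'$, the quasi-isometries $Z\to Z'$ are exactly the products of two $\lambda$-similarities, where $\lambda=m/m'=n/n'$. The group $\mathrm{QI}(Z)$ contains $\mathrm{Sim}(X)\times\mathrm{Sim}(Y)$, with index 2 if there is a 1-similarity $X\to Y$ and with index 1 otherwise.*

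For coprime integers $a>b\ge1$, let $\Gamma_{a/b}=\mathbb Z[1/ab]\rtimes_{a/b}\mathbb Z$.

**Corollary D.** *The groups $\Gamma_r$ and $\Gamma_{r'}$ are quasi-isometric if and only if $r^i=r'^{\,j}$ for some positive integers $i,j$.*

For integers $r,r'$ this is the theorem of Farb and Mosher. For $b\ge2$ the groups are not finitely presented, and their model spaces have equal exponents and are not Lie groups.

Some branching is necessary in Theorem A, since $T\bowtie\mathbb R=T$ for a tree $T$. I do not know whether bounded growth and positive lower growth of both factors suffice.

### 1.4 Method and credit

We work in asymptotic cones equipped with a counting dimension. This is Hrushovski's coarse pseudofinite dimension [H], whose required properties we reprove.

Three ideas come from [EFW1]: differentiating along vertical lines, the rigidity of vertical quadrilaterals, and counting points on a horocycle that blocks a family of paths. Volume is also used in [O] to prevent height profiles from folding. The main new step is Lemma 4.1, which bounds the branching of the target in terms of the slower factor of the source.

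## 2. Preliminaries

If $x,\bar x$ lie on vertical lines $\xi,\bar\xi$, then two applications of (H1) give
$$d(\xi(t),\bar\xi(t))\le4\delta\qquad\text{for }t\le\langle x,\bar x\rangle.\tag{1}$$

### 2.1 Admissible spaces

Let $X$ be admissible, and let $h$ be the Busemann function of a ray $V$. Then $\langle x,y\rangle=\lim_{t\to\infty}\big((x|y)_{V(t)}-t\big)$, where $(\cdot|\cdot)$ is the Gromov product. This gives (H1). Geodesic completeness and convexity give (H2) [F1, §1.3].

By [F1, Lemma 3.2], the horospherical measure of $D(x,r)$ is $\asymp e^{mr}$ for all large $r$. Take maximal separated sets, with a large separation constant, in the horospheres of integer height. Comparing measures shows that their union is a net of bounded growth with $N(x,r)\asymp e^{mr}$.

Ferragut's metric on $Z$ equals $d_X+d_Y-|\Delta h|+O(1)$, where $\Delta h$ is the height difference [F2, Corollary 4.13]. It is therefore quasi-isometric to ours.

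### 2.2 Cones

Fix a nonprincipal ultrafilter $\omega$, scales $R_k\to\infty$, and base points $o_k\in Z$ and $o'_k\in Z'$. Limits and "almost all $k$" refer to $\omega$. Let $\mathbf X,\mathbf Y,\mathbf X',\mathbf Y'$ be the asymptotic cones of the factors, with heights measured from the base points and divided by $R_k$. By (H2), the cones of $Z$ and $Z'$ are $\mathbf Z=\mathbf X\bowtie\mathbf Y$ and $\mathbf Z'=\mathbf X'\bowtie\mathbf Y'$.

The cone of a factor is horopointed with $\delta=0$, so it is a real tree. For $t\le h(x)$, the *ancestor* $x[t]$ is the unique point at height $t$ vertically below $x$. The *meet* $x\wedge z$ is the highest common ancestor, and its height is $\langle x,z\rangle$. We use three standard facts about trees.

- **(T1)** If a path stays at height $\ge t$, all its points have the same ancestor at height $t$.
- **(T2)** Every path from $x$ to $z$ passes through $x\wedge z$.
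- **(T3)** If $x\wedge z$ is at distance at least $r$ from both $x$ and $z$, then moving $x$ and $z$ by less than $r$ does not change their meet.

A *vertical segment* over $[\alpha,\beta]$ in $\mathbf Z$ is specified by points $\xi\in\mathbf X$ and $\eta\in\mathbf Y$ of heights $\beta$ and $-\alpha$. It consists of the points
$$p_t=(\xi_t,\eta_t),\qquad \xi_t=\xi[t],\quad\eta_t=\eta[-t].$$
By (T1), a path in $\mathbf Z$ or $\mathbf Z'$ with strictly monotone height is the unique vertical segment between its endpoints.

A *limit map* is a bilipschitz bijection $F:\mathbf Z\to\mathbf Z'$ of the form $[p_k]\mapsto[f_k(p_k)]$, for some maps $f_k:Z\to Z'$. All our results follow from the next theorem.

**Theorem 2.1.** *Let $X,Y$ satisfy (G), let $X',Y'$ have bounded growth, and let $F$ be a $K$-bilipschitz limit map. Then $h\circ F=\phi\circ h$ for a $K$-bilipschitz function $\phi:\mathbb R\to\mathbb R$. If the target factors are ordered so that $\phi$ is increasing, then $F$ is a product map.*

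We keep these hypotheses throughout §§3–5.

## 3. A counting dimension

Let $V$ be the disjoint union of nets in the four factors, with a common growth constant $\Lambda$. A *relation* is a sequence $S=(S_k)$ of subsets of a fixed power of $V$. A tuple $a$ of sequences in $V$ *satisfies* $S$ if $a_k\in S_k$ for almost all $k$. When the variables are split into two groups, we write $S_k(b)=\{a:(a,b)\in S_k\}$.

We start from the following relations, for each net and each rational $\kappa$:

- $v$ and $w$ are in the net, and $d(v,w)\le\kappa R_k$;
- $v$ is in the net and is within $\kappa R_k$ of the base point;
- $v$ is in the net, and its height relative to the base point is at most $\kappa R_k$;
- some $p\in Z$ has $d(p,(x,y))\le\kappa R_k$ and $d(f_k(p),(x',y'))\le\kappa R_k$.

Let $\mathcal L$ be any countable family that contains these relations and is closed under Boolean operations, permuting variables, adding dummy variables, and the operations
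$$S\longmapsto\big(\{b:|S_k(b)|\le e^{\kappa R_k}\}\big)_k\qquad(\kappa\in\mathbb Q).\tag{2}$$
Taking $\kappa<0$ and complementing shows that $\mathcal L$ is closed under projections.

Call $S$ *$\kappa$-small* if all its fibres $S_k(b)$ have at most $e^{\kappa R_k}$ elements. For finite tuples $a,b$ of sequences that represent points of the cones, define
$$\dim(a\mid b)=\inf\{\kappa\in\mathbb Q:(a,b)\text{ satisfies a }\kappa\text{-small relation in }\mathcal L\}\in[0,\infty).$$
By (2), it is equivalent to require the bound only for the fibres $S_k(b_k)$, for almost all $k$.

We use the following *diagonal principle*. Consider countably many conditions on countably many unknown sequences, each saying that some tuple of known and unknown sequences satisfies some relation. If every finite set of conditions has a solution, then all the conditions have a common solution. Indeed, choose a solution of the first $j$ conditions, valid for $k\in I_j\in\omega$. At index $k$, use the solution belonging to the largest $j\le k$ with $k\in I_j$.

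An inequality $\dim(a\mid c)\ge\theta$ is a countable list of such conditions: it says that $(a,c)$ avoids every $\kappa$-small relation of $\mathcal L$ with $\kappa<\theta$. This gives a selection principle.

> **(S)** Suppose that countably many conditions are imposed on $a$, and that any finitely many of them are met by at least $e^{(\theta-o(1))R_k}$ values of $a_k$. Then for every $c$ there is a solution with $\dim(a\mid c)\ge\theta$.

The reason is that finitely many $\kappa$-small relations with $\kappa<\theta$ cannot exclude all of these values.

**Lemma 3.1.** *We have $\dim(a\mid b,c)\le\dim(a\mid b)$ and*
$$\dim(a,b\mid c)=\dim(b\mid c)+\dim(a\mid b,c).$$
*Consequently $\dim(a\mid c)\le\dim(a\mid b)+\dim(b\mid c)$. If $a,b$ represent points of the same tree, then $\dim(a\mid b)\le\Lambda d(a,b)$.*

*Proof.* The first inequality follows by adding dummy variables. In the chain rule, "$\le$" follows by intersecting two small relations.

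For "$\ge$", let $(a,b,c)$ satisfy a relation $S\in\mathcal L$ that is $\kappa$-small over the last group of variables. Let $\kappa'<\dim(a\mid b,c)$ be rational. Then $(b,c)$ satisfies the relation $|S_k(b,c)|>e^{\kappa'R_k}$, which is $(\kappa-\kappa')$-small. Hence $\dim(b\mid c)\le\kappa-\kappa'$.

The last assertion follows from bounded growth. ∎

Thus $\dim$ depends only on the points represented, and it is Lipschitz in each entry. From now on its arguments are tuples of cone points.

Say that $b$ *determines* $a$ if $\dim(a\mid b)=0$. Say that $a$ and $c$ are *independent over* $b$ if $\dim(a\mid b,c)=\dim(a\mid b)$. By the chain rule, independence is symmetric. It persists when $c$ is replaced by a tuple that $c$ determines, and by symmetry the same holds for $a$.

**Lemma 3.2.**

1. *A point determines its ancestors. The points $p$ and $F(p)$ determine each other.*
2. *Let $x$ lie in the cone of a factor $T$, and let $r>0$. Every descendant $z$ of $x$ at distance $r$ has $\dim(z\mid x)\le\overline m(T)\,r$. For every tuple $c$, some such $z$ has $\dim(z\mid x,c)\ge\underline m(T)\,r$.*
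3. *For all tuples $a,b,c$, there is a copy $\tilde a$ of $a$ over $b$ that is independent of $c$ over $b$.*

Here "*copy over* $b$" means the following. Form any finitely many points from $(a,b)$ by taking ancestors and applying $F^{\pm1}$. Then the same operations can be applied to $(\tilde a,b)$, and the two resulting tuples have the same heights, distances and values of $\dim$.

*Proof.* (1) In each case the point in question is characterised by heights, distances and the graph of $F$. Impose the corresponding starting relations with tolerance $\varepsilon$, together with a bound on the distance to the base point. Every sequence in the resulting fibres represents a point within $O(\varepsilon)$ of the desired one. So for almost all $k$, the fibre lies in a ball of radius $O(\varepsilon)R_k$ and has at most $e^{O(\varepsilon)R_k}$ elements. Let $\varepsilon\to0$.

(2) Let $\hat x_k$ lie at distance $rR_k$ above $x_k$ on a vertical line. The starting relations confine $z_k$ to the net points with
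$$|h(z_k)-h(\hat x_k)|\le\varepsilon R_k,\qquad d(z_k,x_k)\le(r+\varepsilon)R_k.$$
These points lie within $\varepsilon R_k$ of $D(\hat x_k,(r+\varepsilon)R_k)$. Their number is therefore at most $e^{(\overline m(T)r+O(\varepsilon))R_k}$, which gives the upper bound.

Conversely, by (H1), every sequence of net points within $r_0$ of $D(\hat x_k,rR_k)$ represents a descendant of $x$ at distance $r$. Apply (S).

(3) Require $(\tilde a,b)$ to satisfy every relation of $\mathcal L$ that $(a,b)$ satisfies. By the definition of $\dim$, principle (S) applies with $\theta=\dim(a\mid b)$. It gives a solution with $\dim(\tilde a\mid b,c)\ge\theta$. Since $\mathcal L$ is closed under complements, the two tuples satisfy exactly the same relations. So $\dim(\tilde a\mid b)=\theta$, which proves independence.

For any further tuple $e$, closure under projections and the diagonal principle give $\tilde e$ such that $(a,b,e)$ and $(\tilde a,b,\tilde e)$ satisfy the same relations. Ancestors and $F^{\pm1}$ are characterised by these relations, so $\tilde a$ is a copy. ∎

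## 4. Generic segments do not fold

Call a vertical segment $p_t=(\xi_t,\eta_t)$ over $[\alpha,\beta]$ *generic* if, for all $s\le t$ in $[\alpha,\beta]$,
$$\dim(\xi_t\mid\xi_s,\eta)\ge n(t-s),\qquad \dim(\eta_s\mid\eta_t,\xi)\ge n(t-s).\tag{3}$$
Subsegments of generic segments are generic. Fix a generic segment and write
$$F(p_t)=(x_t,y_t),\qquad\psi(t)=h(x_t).$$
These functions of $t$ are $K$-Lipschitz.

**Lemma 4.1.** *If $t\in(\alpha,\beta)$ and $\psi'(t)<0$, then*
$$\liminf_{s\uparrow t}\frac{\dim(x_s\mid x_t)}{t-s}\le n.$$

*Proof.* Put $C=2K^2$. For small $r>0$ put $\sigma=t-r$ and $\tau=t+Cr$. On $[\sigma,\tau]$, the function $\psi$ is uniformly within $o(r)$ of a decreasing affine function.

Let $s\le s'$ lie in $[\sigma,\tau]$. By (T1), $x_{s'}$ is within $o(r)$ of an ancestor of $x_s$, and $y_s$ is within $o(r)$ of an ancestor of $y_{s'}$. Hence
$$\dim(x_{s'}\mid x_s)=o(r),\qquad\dim(y_s\mid y_{s'})=o(r).\tag{4}$$
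All error terms in this proof are bounded in terms of $\psi,t,K,\Lambda$ and $r$ alone.

*Step 1: a second segment.* Let $\tilde\xi$ be a copy of $\xi$ over $(\xi_\sigma,\eta)$, independent of $\xi$ over that tuple. The segment $\tilde p_s=(\tilde\xi_s,\eta_s)$ is generic. Its image $(\tilde x_s,\tilde y_s)$ has the same height function $\psi$, so it also satisfies (4).

We have $\tilde p_\sigma=p_\sigma$. For $s>\sigma$, independence and (3) give $\dim(\tilde\xi_s\mid\xi,\eta)>0$, so $\tilde\xi_s\ne\xi_s$. Therefore
$$\xi_t\wedge\tilde\xi_t=\xi_\sigma .$$

*Step 2: a detour in the target.* Let $v$ be the ancestor of $x_\sigma$ at height $\min_{[\sigma,t]}\psi$. By (T1), both $x_t$ and $\tilde x_t$ are within $o(r)$ of $v$.

Let $w$ be a copy of $x_\sigma$ over $v$, independent of $(\xi,\tilde\xi,\eta)$ over $v$. Choose a vertical line through $w$. For $s\in[\sigma,t]$, let $w_s$ be its point at height $\psi(s)$. Each $w_s$ has $v$ as an ancestor.

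The two paths
$$s\mapsto(w_s,y_s),\qquad s\mapsto(w_s,\tilde y_s)\qquad(\sigma\le s\le t)$$
lie in $\mathbf Z'$ and agree at $s=\sigma$. Their union is a path whose endpoints are within $o(r)$ of $F(p_t)$ and $F(\tilde p_t)$. Pull this path back by $F$. By (T3) and (T2), the preimage contains a point $q=(\xi_\sigma,z)$.

Suppose that $F(q)=(w_s,y_s)$. If instead $F(q)=(w_s,\tilde y_s)$, use the second segment in (5), (7) and (8) below; nothing else changes.

We have $d(w_s,v)\le K(t-s)+o(r)$ and $d(y_s,y_t)\le K(t-s)$. Since $q$ has height $\sigma$,
$$r\le d(q,p_t)\le K^2(t-s)+o(r).\tag{5}$$
For small $r$ this gives $r/C\le t-s\le r$ and $d(z,\eta_t)\le Cr$. The last inequality implies that $\eta_\tau$ is an ancestor of $z$. Put $W=(\xi_\sigma,\eta_\tau)$. Since $\overline m(Y)=n$, Lemma 3.2 gives
$$\dim(w_s,y_s\mid W)=\dim(q\mid W)\le n(\tau-\sigma).\tag{6}$$

*Step 3: a lower bound for the same dimension.* The pair $(\xi_\sigma,\eta)$ determines $W$ and $x_\sigma$. By (4), it determines $x_s$ up to dimension $o(r)$. Since $(x_s,y_s)$ determines $p_s$, condition (3) yields
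$$\dim(y_s\mid W)\ge\dim(p_s\mid\xi_\sigma,\eta)-o(r)\ge n(s-\sigma)-o(r).\tag{7}$$

Similarly, $(\xi,\eta_\tau)$ determines $W$ and $y_\tau$. By (4), it determines both $y_s$ and $y_t$ up to dimension $o(r)$. Since $d(v,x_t)=o(r)$,
$$\dim(v\mid y_s,W)\ge\dim(p_t\mid\xi,\eta_\tau)-o(r)\ge n(\tau-t)-o(r).\tag{8}$$

Finally, let $\mu=\min_{[\sigma,s]}\psi$, so that $\mu=\psi(s)-o(r)$. Then $w[\mu]$ is within $o(r)$ of $w_s$, and $x_\sigma[\mu]$ is within $o(r)$ of $x_s$. The tuple $(\xi,\tilde\xi,\eta)$ determines $y_s$, $\tilde y_s$ and $W$. Independence and the copy property therefore give
$$\begin{aligned}\dim(w_s\mid v,y_s,W)&\ge\dim(w[\mu]\mid v)-o(r)\\&=\dim(x_\sigma[\mu]\mid v)-o(r)\\&\ge\dim(x_s\mid x_t)-o(r).\end{aligned}\tag{9}$$

Since $w_s$ determines $v$, the chain rule shows that the left sides of (7), (8) and (9) add up to the left side of (6). Hence
$$\dim(x_s\mid x_t)\le n(t-s)+o(r).$$
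As $r/C\le t-s\le r$, letting $r\to0$ proves the lemma. ∎

**Proposition 4.2.** *The image of a generic segment has strictly monotone height.*

*Proof.* Suppose that $\psi$ is not injective. On some nondegenerate subinterval it then takes equal values at the two endpoints, and this value is its maximum or its minimum there. Pass to that subinterval. The hypotheses on the target are symmetric, so after possibly exchanging its factors we have
$$\psi(\alpha)=\psi(\beta)=\max\psi.$$
By (T1), $y_\alpha=y_\beta$.

Consider the Lipschitz function $G(t)=\dim(x_t\mid p_\beta)$. We have $G(\beta)=0$. Since $p_\beta$ determines $y_\alpha$, condition (3) gives
$$G(\alpha)=\dim(p_\alpha\mid p_\beta)\ge n(\beta-\alpha).$$

Let $t$ be an interior point at which $G$ and $\psi$ are differentiable. For $s<t$ we have $G(s)-G(t)\le\dim(x_s\mid x_t)$.

- If $\psi'(t)\ge0$, then by (T1) the point $x_s$ is within $o(t-s)$ of an ancestor of $x_t$. So $-G'(t)\le0$.
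- If $\psi'(t)<0$, then Lemma 4.1 gives $-G'(t)\le n$.

Integrating, we obtain
$$n(\beta-\alpha)\le G(\alpha)-G(\beta)\le n\,\big|\{t:\psi'(t)<0\}\big|.$$
Since $n>0$, we get $\psi'<0$ almost everywhere. This contradicts $\psi(\alpha)=\psi(\beta)$. ∎

## 5. Proof of Theorem 2.1

Let $x$ lie in $\mathbf X$ or $\mathbf Y$, and let $c$ be a tuple. Call a descendant $\xi$ of $x$ *$c$-generic above $x$* if
$$\dim(\xi[t]\mid\xi[s],c)\ge n(t-s)\qquad\text{for }h(x)\le s\le t\le h(\xi).$$
The left side equals $\dim(\xi[t]\mid c)-\dim(\xi[s]\mid c)$. It is therefore unchanged if we add to $c$ a tuple independent of $\xi$ over $c$. It follows that a vertical segment is generic whenever $\xi$ and $\eta$ are $c$-generic above $\xi_\alpha$ and $\eta_\beta$ respectively, and are independent over $c$.

**Lemma 5.1.** *Let $x$, in $\mathbf X$ or $\mathbf Y$, be an ancestor of an entry of $c$. Let $\beta>h(x)$, and let $e$ be any tuple. There are points $\xi^1,\xi^2$ at height $\beta$ with $\xi^1\wedge\xi^2=x$, each $c$-generic above $x$ and independent of $e$ over $c$.*

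*Proof.* Both source factors have lower growth at least $n$. Given a finite partition of $[h(x),\beta]$, apply Lemma 3.2(2) to its intervals in succession. By the chain rule, the resulting descendant satisfies the required inequalities at all pairs of partition points.

Now apply the diagonal principle, with one unknown for each dyadic subdivision point. This gives a descendant $\xi$ that satisfies the inequalities at a dense set of heights. By continuity, $\xi$ is $c$-generic.

Take copies $\xi^1,\xi^2$ of $\xi$ over $c$, the first independent of $e$ and the second independent of $(e,\xi^1)$. For $t>h(x)$ we have $\dim(\xi^2[t]\mid\xi^1,c)>0$. So $\xi^1[t]\ne\xi^2[t]$. ∎

**Lemma 5.2.** *If four vertical segments form an embedded loop in $\mathbf Z'$, then any two opposite corners share a coordinate.*

*Proof.* If the height had only one local maximum on the loop, the loop would consist of two monotone arcs with the same endpoints. These arcs would coincide. So the corners are alternately maxima and minima.

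The two sides at a maximum have the same $\mathbf X'$-coordinate at equal heights, and they separate immediately. Hence the $\mathbf Y'$-coordinate of either maximum is the meet of the $\mathbf Y'$-coordinates of the two minima. Symmetrically, the two minima have the same $\mathbf X'$-coordinate. ∎

*Proof of Theorem 2.1.* Let $p=(x,y)$ and $\bar p=(x,\bar y)$ have height $\alpha$. We first show that $F(p)$ and $F(\bar p)$ have the same height.

Put $c=(x,y,\bar y)$, and choose $\beta>\alpha$ with $y[-\beta]=\bar y[-\beta]$. Lemma 5.1 gives $c$-generic points $\xi^1,\xi^2$ at height $\beta$ with meet $x$. Put
$$q^i_t=(\xi^i[t],y[-t])\qquad(\alpha\le t\le\beta).$$

Fix $t>\alpha$. Lemma 5.1 also gives $c$-generic points $\eta^1,\eta^2$ at height $-\alpha$ with meet $y[-t]$, each independent of $(\xi^1,\xi^2)$ over $c$. The four segments from the points $(x,\eta^j)$ to the points $q^i_t$ are generic and form an embedded loop. By Proposition 4.2 and Lemma 5.2, the points $F(q^1_t)$ and $F(q^2_t)$ share a coordinate.

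These two points are distinct, so they share exactly one coordinate. Each of the two possibilities is a closed condition on $t\in(\alpha,\beta]$. By connectedness, the same one holds for all $t$.

Say that the $\mathbf Y'$-coordinates agree; the other case is symmetric. The $\mathbf X'$-coordinates are then distinct points of equal height. By (T3), their meet is locally constant in $t$, hence constant. As $t\downarrow\alpha$, both points tend to the $\mathbf X'$-coordinate of $F(p)$. So that coordinate is the meet of the $\mathbf X'$-coordinates of $F(q^1_\beta)$ and $F(q^2_\beta)$.

The same argument applies to $\bar p$, with the same $\xi^1,\xi^2$ and the same endpoints $q^1_\beta,q^2_\beta$. Therefore $F(p)$ and $F(\bar p)$ share a coordinate, and in particular they have the same height.

Condition (3) and Lemma 5.1 are symmetric in $\mathbf X$ and $\mathbf Y$. So the same conclusion holds for two points with a common $\mathbf Y$-coordinate. Thus $h\circ F=\phi\circ h$ for a continuous function $\phi$.

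There are generic segments over every interval, so $\phi$ is strictly monotone. Hence $F$ maps all vertical segments to vertical segments. On these, distance equals height difference, so $\phi$ is $K$-bilipschitz.

Suppose that $\phi$ is increasing. The points $p,\bar p$ above are joined by a path that stays at height $\ge\alpha$. Its image stays at height $\ge\phi(\alpha)$. By (T1), $F(p)$ and $F(\bar p)$ have the same $\mathbf X'$-coordinate. Symmetrically, the $\mathbf Y'$-coordinate of $F(x,y)$ depends only on $y$. ∎

**Lemma 5.3.** *If the four factors have uniform growth and $\phi$ is increasing, then $\phi$ is affine with slope $m/m'=n/n'$.*

*Proof.* Let $p$ have height $t$. By Lemma 3.2, the maximum of $\dim(q\mid p)$ over the points $q$ at distance $r$ vertically above $p$ is $mr$. The map $F$ preserves $\dim$. It carries these points onto the points at distance $\phi(t+r)-\phi(t)$ vertically above $F(p)$. Hence $mr=m'\big(\phi(t+r)-\phi(t)\big)$. The points below $p$ give the corresponding identity for $n$ and $n'$. ∎

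## 6. Proof of Theorem A

Bounded growth passes to subsets, finite products and quasi-isometric spaces. The factors $X'$ and $Y'$ embed isometrically in $Z'$, so they have bounded growth. Let $\delta$ be a common constant in (H1), and write $f=(f_1,f_2)$. In this section, the $O(1)$ terms depend only on $K$, $A$ and the spaces.

*Step 1: vertical lines.* Let $\gamma(t)=(\xi(t),\eta(-t))$ be a vertical line of $Z$, and put $u=h\circ f\circ\gamma$. We claim that for all sufficiently large $L$, uniformly in $f$, $\gamma$ and $t$, the increments
$$u(t+L)-u(t),\qquad u(t+2L)-u(t+L)$$
have the same sign and have absolute value at least $L/(2K)$.

If not, take counterexamples with $L_k\to\infty$. Use the scales $R_k=L_k$ and the base points $\gamma_k(t_k)$ and $f_k\gamma_k(t_k)$. The resulting limit map contradicts Theorem 2.1.

Fix such an $L\ge2K\delta$. Then $u$ is a quasi-isometry of $\mathbb R$ with uniform constants. By (1), two lines with the same $\xi$ stay close as $t\to+\infty$, and two lines with the same $\eta$ stay close as $t\to-\infty$. So all the functions $u$ have the same orientation. After exchanging $X'$ and $Y'$ if necessary, they are all coarsely increasing.

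For $s\le t$ we now have
$$\langle f_1\gamma(s),f_1\gamma(t)\rangle\ge u(s)-O(1),\qquad \langle f_2\gamma(s),f_2\gamma(t)\rangle\ge-u(t)-O(1).\tag{10}$$
To see this, put $z_j=f_1\gamma(s+jL)$ and $M=KL+A$. Then $h(z_{j+1})\ge h(z_j)+\delta$ and $\langle z_j,z_{j+1}\rangle\ge h(z_j)-M$. Apply (H1) to $z_i,z_{i+1},z_j$ and induct on $j-i$. This gives $\langle z_i,z_j\rangle\ge h(z_i)-M-\delta$ for $i<j$, which proves the first inequality. The second is symmetric.

*Step 2: branching.* Since $\underline m(X)>0$, there is $b$ such that every disc $D(z,b)$ in $X$ contains a point more than $4\delta$ from $z$.

Given $x\in X$, take a vertical line $\xi_1$ through $x$. Take a vertical line $\xi_2$ through a point of $D(\xi_1(h(x)+b),b)$ that is more than $4\delta$ from the centre. By (1),
$$d(\xi_2(h(x)),x)\le4\delta,\qquad \langle\xi_1(s),\xi_2(s')\rangle<h(x)+b\quad\text{for all }s,s'.\tag{11}$$

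*Step 3: $f_1$ coarsely depends only on $x$.* Let $p=(x,y)$ and $\bar p=(x,\bar y)$, labelled so that $h(fp)\le H:=h(f\bar p)$. Choose vertical lines $\eta,\bar\eta$ through $y,\bar y$, and put
$$\gamma_i(t)=(\xi_i(t),\eta(-t)),\qquad\bar\gamma_i(t)=(\xi_i(t),\bar\eta(-t)).$$
Choose $s_i\ge h(x)$ so that $p_i=\gamma_i(s_i)$ satisfies $h(fp_i)=H+O(1)$.

For large $T$, the points $\gamma_i(T)$ and $\bar\gamma_i(T)$ are $4\delta$-close. So (10) and (H1) give $\langle f_1p_i,f_1\bar p\rangle\ge H-O(1)$. Both points have height $H+O(1)$, and therefore
$$d(f_1p_i,f_1\bar p)=O(1).$$
In the same way, $\langle f_2p_i,f_2p\rangle\ge-H-O(1)$ for $i=1,2$. By (H1), this gives $d(f_2p_1,f_2p_2)=O(1)$.

Thus $fp_1$ and $fp_2$ are at bounded distance, and hence so are $p_1$ and $p_2$. By (11), $s_1\le h(x)+O(1)$. So $d(p,p_1)=O(1)$, and
$$d(f_1p,f_1\bar p)=O(1).$$
Symmetrically, $f_2(x,y)$ depends only on $y$, up to $O(1)$.

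*Step 4: the product map.* Fix a vertical line $\gamma_0(t)=(\xi_0(t),\eta_0(-t))$ and put $\phi=h\circ f\circ\gamma_0$. By Step 3, $h\circ f=\phi\circ h+O(1)$.

Define $f_X(x)$ by moving $f_1(x,\eta_0(-h(x)))$ along a vertical line to height $\phi(h(x))$. Define $f_Y(y)$ by moving $f_2(\xi_0(-h(y)),y)$ to height $-\phi(-h(y))$. Then $(f_X,f_Y)$ maps $Z$ to $Z'$ and is within $O(1)$ of $f$.

The map $x\mapsto(x,\eta_0(-h(x)))$ is an isometric embedding. So $f_X$ is coarsely Lipschitz, and
$$d(x,\bar x)\le K\max\big(d(f_Xx,f_X\bar x),\,K|h(x)-h(\bar x)|\big)+O(1).$$
Since $\phi$ is a quasi-isometry, $|h(x)-h(\bar x)|$ is bounded by an affine function of $d(f_Xx,f_X\bar x)$. Thus $f_X$ is a quasi-isometric embedding. It is coarsely onto because $f$ is. The same holds for $f_Y$. ∎

## 7. Proof of Theorem B

An SBE induces a bilipschitz bijection on every cone with fixed base points. It also has an inverse SBE, up to sublinear error.

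**(1)** Define $\phi$ and $\hat f=(f_X,f_Y)$ by the formulas in Step 4 of §6. Apply Theorem 2.1 with fixed base points and arbitrary scales. It gives $|\phi(t)|\ge t/(2K)$ for all large $t$. Since $\phi$ varies by $o(t)$ on $[t,t+1]$, its sign is eventually constant. Exchange the target factors if necessary to make this sign positive.

Every limit of $f$ with fixed base points is now a product map with increasing height function. By construction, $\hat f$ induces the same limit map. If $|p_k|\to\infty$ and $d(fp_k,\hat fp_k)\ge\varepsilon|p_k|$, then the scales $R_k=|p_k|$ give a contradiction.

**(2)** The equality of the ratios is Lemma 5.3. Let $\mathbb H_m=(\mathbb R^2,\,dt^2+e^{2mt}dx^2)$, with height $t$. This space has regular growth $m$, and $\mathrm{Sol}(m,n)$ is quasi-isometric to $\mathbb H_m\bowtie\mathbb H_n$. The ratio $m/n$, up to inversion, determines the group up to isomorphism.

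**(3)** Suppose that $j:\Gamma\to Z$ is an SBE from a finitely generated group, with inverse $\bar j$. Take $R_k=k$ and the fixed base point $o=j(1)$.

For each sequence $g=(g_k)$ in $\Gamma$ with $|g_k|=O(k)$, the maps $p\mapsto j(g_k\bar j(p))$ induce a limit map $F_g:\mathbf Z\to\mathbf Z$. It satisfies $F_g^{-1}=F_{g^{-1}}$ and $F_g(o)=[j(g_k)]$. By Lemma 5.3, $F_g$ cannot exchange the factors, because $m/n\ne n/m$. The same lemma shows that it acts on heights by a translation.

Now carry out the construction of §3 for the identity of $Z$, with $\Gamma$ as an additional net. Include in $\mathcal L$ the distance relations of $\Gamma$, the relations $d(j(g),(x,y))\le\kappa k$, and the graph of inversion. As in Lemma 3.2(1), the sequence $g$ and the point $F_g(o)$ determine each other. So do $g$ and $g^{-1}$.

By Lemma 3.2(2), we can choose $g$ so that $F_g(o)$ lies at distance 1 vertically above $o$ and $\dim(F_g(o)\mid o)=m$. Applying $F_g^{-1}$ shows that $F_{g^{-1}}(o)$ lies at distance 1 vertically below $o$. Therefore
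$$m=\dim(F_g(o)\mid o)=\dim(F_{g^{-1}}(o)\mid o)\le n,$$
a contradiction. ∎

## 8. Proofs of the corollaries

*Proof of Corollary C.* Let $f_X,f_Y,\phi$ be as in §6. We first show that
$$\langle f_Xx,f_X\bar x\rangle=\phi(\langle x,\bar x\rangle)+O(1).\tag{12}$$
Let $\xi,\bar\xi$ be vertical lines through $x,\bar x$, and let $s\le\min(h(x),h(\bar x))$. By (10), $\langle f_X\xi(s),f_Xx\rangle\ge\phi(s)-O(1)$, and likewise for $\bar x$. Taking $s=\langle x,\bar x\rangle$ and using (1) gives "$\ge$".

For "$\le$", choose such an $s$ with $\phi(s)=\langle f_Xx,f_X\bar x\rangle+O(1)$. By (H1), the images of $\xi(s)$ and $\bar\xi(s)$ are at bounded distance. Hence so are the points themselves, and $\langle x,\bar x\rangle\ge s-O(1)$. This proves (12).

Put $t=h(x)$ and $r'=\phi(t)-\phi(t-r)$. By (12), the set $f_X(D(x,r))$ is contained in $D(f_Xx,r'+O(1))$. By (12) and coarse surjectivity, a bounded neighbourhood of this set contains $D(f_Xx,r'-O(1))$. Counting net points gives $e^{mr}\asymp e^{m'r'}$. Thus
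$$\phi(t)=\lambda t+\phi(0)+O(1),\qquad\lambda=m/m'.$$
By (12), $f_X$ is a $\lambda$-similarity. The same argument applies to $f_Y$ and gives $\lambda=n/n'$.

Conversely, two $\lambda$-similarities can be adjusted by a bounded amount so that they multiply heights exactly by $\lambda$. Their product is then a quasi-isometry. For a self-map we have $\lambda=1$, whether or not the factors are exchanged. The description of $\mathrm{QI}(Z)$ follows. ∎

*Proof of Corollary D.* The group $\Gamma_{r^i}$ has finite index in $\Gamma_r$, which proves sufficiency.

For necessity, let $r=a/b$. Put $\mathbb Q_a=\prod_{p\mid a}\mathbb Q_p$ and $\mathbb Z_a=\prod_{p\mid a}\mathbb Z_p$. Let $T_a$ be the tree whose vertices at height $k$ are the cosets of $a^k\mathbb Z_a$ in $\mathbb Q_a$; in particular, $T_1$ is a line. Let
$$M_r=\{(u,v)\in\mathbb H_{\log r}\times T_b:h(u)=h(v)\},$$
with the maximum metric. Both $M_r$ and $T_a$ are horopointed and have regular growth $\log a$.

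The group $\mathbb Z[1/ab]$ is a cocompact lattice in $\mathbb R\times\mathbb Q_b\times\mathbb Q_a$. So the affine action of $\Gamma_r$ on these three rings gives a proper cocompact isometric action on $M_r\bowtie T_a$. By (1), points at distance $d$ in this space are joined by a path of length $O(d+1)$. By the Švarc–Milnor lemma, the space is quasi-isometric to $\Gamma_r$.

Suppose that $\Gamma_r$ and $\Gamma_{r'}$ are quasi-isometric, where $r'=a'/b'$. The space $M_r$ contains a hyperbolic plane, so it is not quasi-isometric to a tree. Corollary C therefore gives $\lambda$-similarities $M_r\to M_{r'}$ and $T_a\to T_{a'}$, with $\lambda=\log a/\log a'$.

The first similarity induces a bijection $\mathbb R\times\mathbb Q_b\to\mathbb R\times\mathbb Q_{b'}$ between the spaces of vertical lines. This bijection multiplies the height at which two lines diverge by $\lambda$, up to $O(1)$. It is therefore a homeomorphism, and it maps a connected component $\mathbb R$ onto a connected component. On that component it is a map $g$ with
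$$|g(x)-g(\bar x)|\asymp|x-\bar x|^{\lambda\log r'/\log r}.$$
A Hölder map of $\mathbb R$ with exponent greater than 1 is constant. Applying this to $g$ and $g^{-1}$ gives $\log r=\lambda\log r'$.

Combine the second similarity with the homothety $\mathbb H_{\log a}\to\mathbb H_{\log a'}$ of ratio $\lambda$. This gives a quasi-isometry between $\Gamma_a=\mathrm{BS}(1,a)$ and $\Gamma_{a'}=\mathrm{BS}(1,a')$. Farb and Mosher [FM1] proved that these groups are quasi-isometric only if $a$ and $a'$ have a common positive integer power. Hence $\lambda$ is rational, and $r$ and $r'$ have a common power. ∎
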